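\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\H{{\mathbb H}}
\def\T{{\mathcal T}}
\def\w{\wedge}
\def\eps{\epsilon}
\def\id{\mathrm{id}}
\def\Im{\mathop{\rm Im}\nolimits}
\def\supp{\mathop{\rm supp}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\title{A Runge Theorem for Coassociative 4-folds in $\R^7$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

This paper concerns the global existence of \emph{coassociative} 4-folds in $\R^7$, that is, 4-folds on which the $\mathrm G_2$ 3-form $\varphi$ vanishes. They are calibrated, and locally they are plentiful: every real analytic 3-fold on which $\varphi$ vanishes lies in one \cite[\S IV.4]{HL}. These local solutions are defined only near the initial 3-fold, so one may ask which of them can be found, at least approximately, inside a complete example. We show that all of them can.

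\begin{thm}\label{main}
Let $f:N\to\R^7$ be a coassociative immersion and let $K\subset N$ be compact. For every integer $k\geq0$ and every $\tau>0$ there exist an open set $M$, with $K\subset M\subset N$, and a proper coassociative immersion $f':M\to\R^7$ such that $\|f'-f\|_{C^k(K)}<\tau$.
\end{thm}

Being proper and calibrated, $f'$ is complete and volume-minimizing. No convexity, symmetry or smallness is required of $K$. We do not claim that $f'$ is an embedding or that $M$ has finite topology.

Our starting point is Lotay's work on \emph{2-ruled} 4-folds \cite{Lotay1}, which produces large families of coassociative 4-folds by reducing the problem to equations on a surface. To our knowledge, the complete examples in the literature all come from such reductions \cite{Fox,IKM}, from symmetry \cite{HL}, from complex or special Lagrangian geometry, or from perturbing these (see \cite{Lotay2} for the deformation theory). The model for Theorem \ref{main} is the Runge theorem for proper minimal surfaces of Alarc\'on and L\'opez \cite{AL}. Their proof rests on the Weierstrass representation, for which no coassociative substitute is known.

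Instead we correct almost coassociative 4-folds by attaching many new ends. Small necks act as adjustable point sources in Kapouleas' doubling constructions \cite{Kap}, and ends are added through necks by Fakhi and Pacard \cite{FP} and, for special Lagrangians, by Pacini \cite{Pac}. Here point sources are not enough. The restriction of $\varphi$ to a 4-fold is a closed 3-form, so it has flux lines, and its flux through a 3-chain is not affected by necks which the chain avoids. We therefore also use necks along curves. The difficulty is that flux is conserved, so these necks cannot end. The main new idea is to lead each of them off to infinity through a Harvey--Lawson neck, after a short distance. This makes the correction local, and its estimates uniform.

In \S\ref{models} we describe the model necks, and in \S\ref{pot} we concentrate flux on a graph. In \S\ref{pde} we solve the coassociative equation when the error has a small potential. In \S\ref{flux} we cancel the flux and obtain our main tool, Theorem \ref{correct}: an error smaller than an \emph{absolute} constant can be removed, whatever the geometry of the 4-fold. We prove Theorem \ref{main} in \S\ref{results}. Lastly, in \S\ref{exs}, we show that every compact oriented 4-manifold built from handles of index at most two is a retract of a proper coassociative 4-fold.

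\section{Coassociative 4-folds in $\R^7$}\label{models}

Submanifolds are immersed and carry the induced metric. A \emph{compact 4-fold} is a compact domain with smooth boundary in a slightly larger 4-fold, and we call it coassociative if the larger one is. The letters $C,c$ denote positive absolute constants unless a dependence is shown.

\subsection{The defect}

Write $\R^7=\Im\H\oplus\H$, with points $(y,x)$, and set
\[
\varphi=dy_1\w dy_2\w dy_3-\textstyle\sum_i dy_i\w\omega_i ,
\]
where $\omega_1,\omega_2,\omega_3$ are the self-dual forms $\langle ix,x'\rangle$, $\langle jx,x'\rangle$, $\langle kx,x'\rangle$ on $\H$. Fix a 2-form $\lambda$ with $d\lambda=\varphi$. The stabilizer $\mathrm G_2$ of $\varphi$ is transitive on unit vectors and on coassociative planes. The stabilizer of the plane $\H$ acts by $(y,x)\mapsto(py\bar p,px\bar q)$, for unit quaternions $p,q$.

\begin{dfn}
The \emph{defect} of an immersion $f:X^4\to\R^7$ is the closed 3-form $e=f^*\varphi$. The immersion is \emph{coassociative} if $e=0$. A \emph{potential} is a 2-form $\beta$ with $d\beta=e$.
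\end{dfn}

When $|e|$ is small we orient $X$ by $*\varphi$. A $C^{1,1/2}$ immersion with zero defect is locally a graph solving an elliptic system, so it is smooth after a small reparametrization. We make such reparametrizations without comment.

For $C^1$ maps $F,G$ into $\R^7$, put $F_s=F+s(G-F)$ and
\begin{equation}\label{trans}
\T(F,G)=\int_0^1\varphi(G-F,dF_s\,\cdot\,,dF_s\,\cdot\,)\,ds,\qquad d\T(F,G)=G^*\varphi-F^*\varphi .
\end{equation}
If $|e|$ is small, then $v\mapsto\alpha=\varphi(v,df\,\cdot\,,df\,\cdot\,)$ identifies the normal bundle with a subbundle $E\subset\Lambda^2$. It is close to $\Lambda^2_+$, and equal to it where $e=0$ \cite{McL}. Write $v=v(\alpha)$. Then
\begin{equation}\label{Q}
\T(f,f+v(\alpha))=\alpha+Q(\alpha),\qquad Q=O(|v||dv|),\quad dQ=O(|dv|^2).
\end{equation}
Both $Q$ and $dQ$ are polynomials in $v$ and $dv$.

\subsection{Three models}

For a unit $a\in\Im\H$, the \emph{Harvey--Lawson neck} \cite[\S IV.3]{HL} is the coassociative 4-fold
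\[
H_a=\{(ur\,pa\bar p,\;rp):p\in S^3,\ 0<u<\sqrt5/2\},\qquad r^5u(5-4u^2)^2=25 .
\]
It is diffeomorphic to $S^3\times\R$. As $u\to0$ it has a \emph{planar end}, which over $|x|\geq2$ is the graph of
\[
t_a(x)+O(|x|^{-14}),\qquad t_a(x)=xa\bar x/|x|^6 .
\]
As $u\to\sqrt5/2$ it has a \emph{conical end}, asymptotic at rate $-3/2$ to the Lawson--Osserman cone $C_a=\{(\frac{\sqrt5}2xa\bar x/|x|,x)\}$.

For a unit $v\in\H$ define the plane
\[
Y_v=\{(y,(t+y/\sqrt3)v):t\in\R,\ y\in\Im\H\}.
\]
The next lemma is proved in \S\ref{calc}.

\begin{lem}\label{planes}
The planes $Y_{\pm v}$ are coassociative and meet $\H$ transversally in $\R v$. The plane $Y_{\pm v}$ meets $H_a$ along the curve
\[
p=ve^{\pm\theta a},\qquad \sin\theta=u/\sqrt3,\qquad\text{on which}\quad y=ur\,va\bar v .
\]
This curve runs from the direction $v$ on the planar end out along the conical end, and the intersection along it is uniformly transverse.

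Given a direction in $\R^7$, consider the $a\in S^2$ for which $C_{\pm a}$, and the $v\in S^3$ for which $Y_{\pm v}$, comes within angle $c$ of it. The measures of these two sets tend to zero with $c$, uniformly in the direction.
\end{lem}

Now let $V_0,V_1$ be coassociative planes meeting transversally in a line $\ell$. Then $\Pi_i=V_i\cap\ell^\perp$ are transverse special Lagrangian planes in $\ell^\perp\cong\C^3$. After exchanging them if necessary, their characteristic angles sum to $\pi$. So there is a \emph{Lawlor neck} $L\cong S^2\times\R$, asymptotic at rate $-2$ to $\Pi_0\cup\Pi_1$, with $\ell\times L$ coassociative; see \cite{Law} and \cite[Theorems C, D]{JLT}. Its waist bounds a solid ellipsoid in an associative plane, so its \emph{flux} $\int_{S^2}\lambda$ is nonzero. Dilation by $\mu$ multiplies the flux by $\mu^3$.

With the modulus of the flux fixed, $L$ depends smoothly on $(V_0,V_1)$. Indeed, in logarithmic coordinates the Jacobian of Lawlor's map from parameters to angles has negative off-diagonal entries and zero row sums. So this map is a diffeomorphism modulo scale. It is also permutation equivariant, so it induces a diffeomorphism on symmetric matrices.

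The element $(y,x)\mapsto(y,-x)$ of $\mathrm G_2$ exchanges $Y_v$ and $Y_{-v}$, and reverses the orientation of a sphere linking $\R v$ in $\H$. Hence:
\begin{equation}\label{sign}
\text{the Lawlor necks of }(\H,Y_v)\text{ and }(\H,Y_{-v})\text{ have fluxes of opposite signs.}
\end{equation}

\section{Potentials for the Defect}\label{pot}

\begin{dfn}
A \emph{scale} on $X$ is a smooth function $\sigma>0$. We say that $(X,\sigma)$ has \emph{bounded geometry} if $\sigma^{j}|\nabla^{j+1}\sigma|$ and $\sigma^{j+1}|\nabla^jA|$ are at most $C$ for $0\leq j\leq10$, where $A$ is the second fundamental form. A \emph{cell} is an intrinsic ball $B(x,c\sigma(x))$.
\end{dfn}

We regard currents as differential forms with distributional coefficients, so that an oriented curve is a 3-form.

\begin{lem}\label{smooth}
Let $(X,\sigma)$ have bounded geometry and defect $|e|\leq\eta\leq1$. Suppose that $dT=e-z$, where $T$ is a current of mass at most $\eta\sigma^5$ in each cell. Given $c'>0$, there is a smooth form $\beta$ with
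\[
d\beta=e-\tilde z,\qquad \sigma^{j-1}|\nabla^j\beta|\leq C(c')\,\eta^{1-j/3}\quad(0\leq j\leq3).
\]
Here $\tilde z-z$ is the derivative of a current supported within $c'\sigma$ of $\supp z$, and $\beta$ is supported within $c'\sigma$ of $\supp T\cup\supp e$.
\end{lem}

\begin{proof}
Construct de Rham's regularizing operators $\mathsf R,\mathsf A$ \cite[\S15]{dR} from a cover by cells, split into boundedly many disjoint families. They satisfy $1-\mathsf R=d\mathsf A+\mathsf Ad$ and enlarge supports by at most $c'\sigma$. In the metric rescaled by $\sigma$, the operator $\mathsf R$ is uniformly bounded from measures to $C^3$, and $\mathsf A$ is uniformly bounded on $C^0$ and $C^3$. Put $\beta=\mathsf RT+\mathsf Ae$ and $\tilde z=\mathsf Rz$. This gives the cases $j=0$ and $j=3$, and the others follow by interpolation.
\end{proof}

The next lemma is a version of the Federer--Fleming deformation theorem \cite{FF}.

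\begin{lem}\label{graph}
Let $X$ be oriented with $|e|\leq\eps$, and let $L\subset X$ be compact. For all small $\delta$ there are a finite geodesic graph $\Gamma$, a chain $z=\sum m_II$ on its edges $I$, and a current $T$, such that $dT=e-z$ near $L$ and:
\begin{itemize}
\item[\rm(i)] $|m_I|\leq C\eps\delta^3$, and $T$ has mass at most $C\eps\delta^5$ in each $\delta$-ball;
\item[\rm(ii)] the edges have length comparable to $\delta$, edges with a common vertex meet at angle at least $c$, and other pairs of edges are at least $c\delta$ apart.
\end{itemize}
If $\supp e\subset L$, then $dT=e-z$ everywhere and $z,T$ are supported within $C\delta$ of $\supp e$. The directions of the edges at each point can be made to avoid a prescribed set of sufficiently small measure, provided that this set is fixed on balls of radius $10\delta$ up to a small error.
\end{lem}

\begin{proof}
Take a maximal $\delta$-separated set in a neighbourhood of $L$. Move each point in turn by at most $\delta/10$, so that in normal coordinates it is at least $c\delta$ from the affine span of any three or fewer earlier points nearby, and so that it forms no forbidden direction with them. Each time we avoid boundedly many sets of small relative volume. Join points less than $4\delta$ apart. This gives (ii).

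Let $\psi_p$ be a partition of unity near $L$ subordinate to the balls $B(p,2\delta)$, with $|d\psi_p|\leq C/\delta$. For a test 1-form $\vartheta$ let $u_p(x)=\int_{[p,x]}\vartheta$. The Poincar\'e lemma gives $\vartheta=du_p+\mathsf H_p(d\vartheta)$ on $B(p,2\delta)$, with $|\mathsf H_p(d\vartheta)|\leq C\delta\sup|d\vartheta|$. Hence
\[
\vartheta=d\Big(\sum_p\psi_pu_p\Big)-\sum_{p,q}(u_p-u_q)\psi_q\,d\psi_p+\sum_p\psi_p\mathsf H_p(d\vartheta).
\]
Now $u_p(x)-u_q(x)$ is $\int_{[p,q]}\vartheta$ plus the integral of $d\vartheta$ over a triangle of area $O(\delta^2)$. Wedge with $e$ and integrate. The first term drops out because $de=0$. The integrals over edges define $z$, with coefficients built from $\int e\w\psi_q\,d\psi_p$. The terms containing $d\vartheta$ define $T$. The bounds in (i) follow.
\end{proof}

\section{The Partial Differential Equations}\label{pde}

Given a scale $\sigma$, define norms of 2-forms on $B(x,\sigma(x))$ by
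\[
|\beta|_x=\sigma^{-1}\|\beta\|_{C^{0,1/2}}+\|d\beta\|_{C^{0,1/2}},\qquad
[\alpha]_x=\sigma^{-1}\|\alpha\|_{C^{1,1/2}},
\]
where derivatives and H\"older quotients are made scale invariant using $\sigma$. By \eqref{Q}, for small $\alpha,\alpha'$,
\begin{equation}\label{quad}
|Q(\alpha)-Q(\alpha')|_x\leq C([\alpha]_x+[\alpha']_x)[\alpha-\alpha']_x .
\end{equation}
On anti-self-dual forms $\Delta=2d^-d^*$. So, whenever $\Delta$ can be inverted,
\begin{equation}\label{solve}
\xi=2d^*\Delta^{-1}\beta^-,\qquad\alpha=\beta-d\xi
\end{equation}
defines a self-dual form with $d\alpha=d\beta$. Since $d$ has injective symbol on $\Lambda^2_+$, Schauder estimates bound $\alpha$ locally in $C^{1,1/2}$ in terms of its supremum and the $C^{0,1/2}$ norm of $d\beta$.

\subsection{Inserting one neck}

Linearizing the coassociative condition for $\rho H_a$ as $\rho\to0$ shows that the self-dual form $\Theta_a=\varphi(t_a,\cdot\,,\cdot)$ on $\H\setminus0$ is closed. It is linear in $a$ and decays like $r^{-4}$, where $r=|x|$. Fix a cut-off $\chi$ equal to $1$ for $r\leq1$ and to $0$ for $r\geq3/2$. Fix also a linear operator $\mathcal P$, bounded in H\"older norms, which gives primitives of closed 2-forms on $\{3/4<r<2\}$. Put
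\[
B_a=-d\chi\w\mathcal P\Theta_a,\qquad\text{so that}\quad dB_a=d(\chi\Theta_a).
\]

\begin{lem}\label{moment}
The map $a\mapsto\int B_a^-$ is an isomorphism $\Im\H\to\Lambda^2_-$.
\end{lem}

\begin{proof}
Apply \eqref{solve} to $B_a$ on $\H$. The result equals $(\chi-1)\Theta_a$, since the difference is closed, self-dual and decays. If $\int B_a^-=0$ then $d\xi=O(r^{-5})$, which forces $a=0$.
\end{proof}

Write $\mathbb B_r$ for the ball of radius $r$ in $\H$.

\begin{lem}\label{neck}
Let $\eps$ be small and let $a$ be a unit vector. Suppose that $g:\mathbb B_4\to\R^7$ satisfies $\|g-\id\|_{C^{1,1/2}}\leq\eps$ and $g^*\varphi=0$ on $\mathbb B_{1/2}$. For $|s|\leq\eps$ there is a 2-form $B(g,s)$, supported in $\{1/2\leq r\leq2\}$ and continuous in $(g,s)$ for uniform convergence, such that
\[
\sup_x|B(g,s)-sB_a|_x\leq C\eps|s| .
\]
If $s\neq0$ there is a $C^{1,1/2}$ immersion $\hat g$ of $\mathbb B_4\setminus0$ with
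\[
\hat g^*\varphi=g^*\varphi+dB(g,s).
\]
It equals $g$ outside $\mathbb B_2$ and is $O(\eps)$-close to $g$ in $C^1$ outside $\mathbb B_{1/2}$. On $\mathbb B_{1/2}\setminus0$ it is $O(\eps)$-close, in the scale invariant $C^1$ sense, to $g(0)+|s|^{1/5}H_{\pm a}$ with the planar end truncated, where $\pm$ is the sign of $s$.
\end{lem}

\begin{proof}
Translate, and apply an element of $\mathrm G_2$ which is $O(\eps)$-close to the identity and depends continuously on $dg(0)$, so that $g(0)=0$ with tangent plane $\H$. After a reparametrization which is $O(\eps)$-close to the identity in $C^{1,1/2}$, the map $g$ becomes a graph $G=\id+U$. It is enough to treat $G$ and pull back. Cut $U$ off outside $\mathbb B_3$. Then $|U|+r|dU|\leq C\eps r^{3/2}$. This estimate, and those below, hold with the corresponding scale invariant H\"older bounds.

Let $\rho=|s|^{1/5}$ and let $n$ be the inclusion of $\rho H_{\pm a}$. Its planar end is $\id+V_0$, with $V_0=st_a+O(|s|^3r^{-14})$. Let $\psi$ be a cut-off on this end, equal to $0$ for $r\leq2\rho$ and to $1$ for $r\geq3\rho$, and put $F=n+\psi U$. The form $\T(\id,G)$ is closed on $\mathbb B_{1/3}$, and has a radial primitive $\zeta=O(\eps r^{5/2})$ there. Define
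\[
\Lambda=\T(\id,G)-d((1-\psi)\zeta),\qquad S=\T(n,F)-\Lambda .
\]
Since $\Lambda$ vanishes for $r\leq2\rho$, both forms extend by zero to the whole neck. We have $d\Lambda=G^*\varphi$ and $dS=F^*\varphi-d\Lambda$. For $r\geq3\rho$,
\[
S=\T(n,n+U)-\T(\id,\id+U)=O(|U||dV_0|),\qquad dS=O(|dU||dV_0|).
\]
Hence $|S|+r|dS|\leq C\eps\rho^5r^{-7/2}$. The same bound holds for $2\rho\leq r\leq3\rho$, by direct estimation.

Rescale by $1/\rho$. Then $S$ has norm $O(\eps\rho^{1/2})$ in the sense of Lemma \ref{linear}. For a normal field $v=v(\alpha)$ on the neck, write $\T(F,F+v)=\alpha+Q_F(\alpha)$. Since $dF-dn=O(\eps)$, the map $Q_F$ has Lipschitz constant $O(\eps)$ on the ball of radius $\eps$ in the norms of that lemma. The contraction principle gives $\alpha$, of norm $O(\eps\rho^{1/2})$, with $d\alpha=-d(S+Q_F(\alpha))$. That is,
\[
(F+v)^*\varphi=d\Lambda .
\]
Undoing the rescaling, $v=O(\eps\rho^5)$ on $\{1/4\leq r\leq2\}$. There we have $F+v=G+V$, with $V=st_a+O(\eps|s|)$ in $C^{1,1/2}$, and $\T(G,G+V)$ is closed.

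Define $\hat g$ to be $F+v$ on the part of the neck inside $r=1$, and $G+\chi V$ outside. Put
\[
B(g,s)=\T(G,G+\chi V)-d\big(\chi\,\mathcal P\T(G,G+V)\big),\qquad B(g,0)=0 .
\]
This vanishes where $\chi$ is locally constant, and \eqref{trans} gives the formula for $\hat g^*\varphi$. Replacing $G$ by $\id$ and $V$ by $st_a$, and keeping only the terms linear in $s$, gives $sB_a$. The estimate follows, and it implies continuity at $s=0$. For $s\neq0$, each iterate of the contraction is continuous in $(g,s)$ by the last assertion of Lemma \ref{linear}, and the iterates converge uniformly.
\end{proof}

\subsection{Removing a defect with small potential}

\begin{prop}\label{exact}
There are absolute constants $\eps_1,c_1>0$ with the following property. Let $f:X\to\R^7$ have a scale $\sigma$ and a potential $\beta$ with
\[
|\nabla\sigma|+\sum_{j\leq3}\sigma^{j+1}|\nabla^jA|+\sum_{j\leq2}\sigma^{j-1}|\nabla^j\beta|\leq\eps\leq\eps_1 .
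\]
Let $D\subset X$ be compact, with the balls $B(x,100\sigma(x))$, $x\in D$, relatively compact. Let $K\subset D$ be compact, possibly empty, and let $\Omega\Subset X$ be a smoothly bounded neighbourhood of $K$. Suppose that $\beta=0$ and $\sigma\equiv\delta$ on $\Omega$, where $\delta$ is small in terms of $K$ and $f|_\Omega$ alone.

Then there are a finite set $P$, disjoint balls $U_p\subset X\setminus K$ about its points, of radius comparable to $\sigma(p)$, and an immersion $f':X\setminus P\to\R^7$ which is coassociative near $D\setminus P$. Moreover:
\begin{itemize}
\item[\rm(i)] $\sigma^{-1}|f'-f|+|df'-df|\leq C\eps$ outside the balls $\frac14U_p$;
\item[\rm(ii)] on $U_p\setminus p$ we have $|f'|\geq c_1|f(p)|-\sigma(p)$, and $|f'|\to\infty$ at $p$;
\item[\rm(iii)] $f'\to f$ smoothly on compact subsets of the interior of $K$ as $\delta\to0$.
\end{itemize}
\end{prop}

\begin{proof}
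\emph{Step 1: the weight and the sites.} Let $2l=\dist(K,X\setminus\Omega)$. Put
\[
w=\min\{1,e^{(\dist(\cdot,K)-l)/\delta}\},\qquad\|\beta\|=\sup_x|\beta|_x/w(x),
\]
with $w=1$ if $K$ is empty. The weight varies by a bounded factor on balls of radius $5\sigma$. It equals $1$ on $\supp\beta$, so $\|\beta\|\leq C\eps$. Let $D^+$ be the $20\sigma$-neighbourhood of $D$.

Let $b$ be a small absolute constant, fixed below. Choose a maximal $b\sigma$-separated set of \emph{sites} in the $30\sigma$-neighbourhood of $D$, at distance at least $\delta$ from $K$. Within $b\sigma/3$ of each site choose three disjoint balls $U_j$ of radius $b\sigma/10$, with centres $p_j$. Identify each with $\mathbb B_4$ by projecting to a nearly tangent coassociative plane and rescaling. Give the three balls orthonormal axes $a_j$. By Lemma \ref{planes} we can arrange that the cones $C_{\pm a_j}$ make an angle at least $2c_1$ with $-f(p_j)$. Let $B_j$ be the form $B_{a_j}$ transplanted to $U_j$.

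\emph{Step 2: the linear problem.} We construct a linear map $\mathsf P:\beta'\mapsto(\alpha,(s_j))$, with $\alpha$ a section of $E$, such that
\begin{equation}\label{inverse}
d\alpha+\sum s_j\,dB_j=d\beta'\ \text{ on }D^+,\qquad
\frac{[\alpha]_x}{w(x)^{1/2}}+\frac{|s_j|}{w(p_j)}\leq C\|\beta'\| .
\end{equation}
Take a partition of unity $\psi_K+\sum\psi_i=1$ on $D^+$. Here $\psi_K$ is supported within $10\delta$ of $K$. The $\psi_i$ are supported in balls $B(x_i,\sigma)$ at distance at least $3\delta$ from $K$, and the balls $B(x_i,5\sigma)$ have bounded overlap.

On $B(x_i,5\sigma)$ use flat coordinates from a nearly tangent coassociative plane, rescaled so that $\sigma=1$. Split $\psi_i\beta'$ into pieces supported within $2b$ of the sites. By Lemma \ref{moment}, we can subtract from each piece a combination of the three forms $B_j$ at its site so that the anti-self-dual part has integral zero. The subtracted terms have $L^1$ norm at most $C$ times that of the piece. Call the sum of the modified pieces $\beta_i$, and apply \eqref{solve} to it on $\R^4$.

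The pieces have diameter $O(b)$ and their anti-self-dual parts have mean zero. So $\xi=O(b\,w\|\beta'\|)$, with all derivatives, outside the ball of radius $3$. Let $\chi_i$ be a cut-off between radii $3$ and $4$. Then
\[
\chi_i(\beta_i-d\xi)=\beta_i-d(\chi_i\xi)+d\chi_i\w\xi .
\]
Let $\alpha_i$ be the projection of the left-hand side to $E$. We have $[\alpha_i]_x\leq C(b)w\|\beta'\|$, and $E$ is $O(\eps)$-close to the flat $\Lambda^2_+$. So $d\alpha_i=d(\beta_i+R_i\beta')$, where
\[
|R_i\beta'|_x\leq(Cb+C(b)\eps)\,w\|\beta'\| .
\]

On $\Omega$ the immersion is coassociative, so $E=\Lambda^2_+$ and no component is closed. The Dirichlet problem for $\Delta$ on $\Lambda^2_-$ is invertible there. Indeed, an element of the kernel is coclosed and vanishes on the boundary, so it is zero by unique continuation. Apply \eqref{solve} to $\psi_K\beta'$ on $\Omega$. Multiply the result by a cut-off $\chi_K$ supported in $\Omega$ and equal to $1$ within $3l/2$ of $K$. Since $w\leq Ce^{-l/\delta}$ on $\supp\psi_K$, the resulting form $\alpha_K$ and the error $R_K\beta'=d\chi_K\w\xi$ have local norms at most
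\[
C(K,\Omega)\,\delta^{-2}e^{-l/\delta}\|\beta'\|\leq e^{-l/2\delta}\|\beta'\| .
\]
Here $e^{-l/2\delta}\leq w^{1/2}$ everywhere, and $w=1$ on the support of the error.

Choose $b$, then $\eps_1$, then $\delta$, so that $R=R_K+\sum R_i$ has norm at most $1/2$. Summing the local solutions and precomposing with $(1+R)^{-1}$ gives \eqref{inverse}. The local solution operators are continuous for uniform convergence on bounded sets, and hence so is $\mathsf P$.

\emph{Step 3: the nonlinear problem.} Let $J$ be the set of $j$ with $U_j\subset D^+$. Let $\mathcal K$ be the set of forms $h=\sum_{j\in J}h_j$ with $\|h\|\leq\eps$, where $h_j$ is supported in the annulus $\{1/2\leq r\leq2\}$ of $U_j$. This set is convex, and compact for uniform convergence. By \eqref{quad} and \eqref{inverse}, for $h\in\mathcal K$ the equation
\[
(\alpha,s)=-\mathsf P(\beta+Q(\alpha)+h)
\]
has a unique solution of size $O(\eps)$, by contraction. It depends continuously on $h$. The immersion $g=f+v(\alpha)$ satisfies
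\[
g^*\varphi=-d\Big(\sum s_jB_j+h\Big)\quad\text{on }D^+ .
\]
In particular $g$ is coassociative on the inner ball of each $U_j$, $j\in J$, so Lemma \ref{neck} applies. Put $h_j'=B(g,s_j)-s_jB_j$. Then $\|h'\|\leq C\eps^2\leq\eps$, so $h\mapsto h'$ is a continuous map of $\mathcal K$ to itself. By Schauder's theorem it has a fixed point.

At the fixed point, replace $g$ by $\hat g$ on each $U_j$ with $j\in J$ and $s_j\neq0$. The result $f'$ has zero defect near $D$. Properties (i) and (ii) follow from Lemma \ref{neck} and the choice of axes. On $K$ we have $[\alpha]_x\leq Ce^{-l/2\delta}$, so (iii) follows from elliptic regularity.
\end{proof}

\section{Cancelling the Flux}\label{flux}

A defect of size $\eps$ need not have a potential of size $\eps\sigma$, because it may have flux through large 3-chains. We now change the 4-fold so that it does. Desingularizing coassociative 4-folds along intersection curves by Lawlor necks is an idea we know from lectures of Lotay on work with Kapouleas. We need only an approximate version, which is proved here.

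\begin{prop}\label{surgery}
For each $\eta>0$ there is $\eps>0$ with the following property. Let $f:X\to\R^7$ have compactly supported defect with $|e|\leq\eps$, and let $X$ be a relatively compact open subset of a larger 4-fold. For small $\delta$ there are an open set $X_2\subset X$, an immersion $f_2:X_2\to\R^7$, a scale $\sigma$, a potential $\beta$ for $f_2$ and a smooth map $\kappa:X_2\to X$ as follows.

There is a neighbourhood $Z$ of $\supp e$, of radius $O(\delta)$, outside which $X_2=X$, $f_2=f$, $\kappa=\id$, $\sigma=\delta$ and $\beta=0$. We have $\kappa(Z\cap X_2)\subset Z$. Writing $h=\delta+|f_2-f\circ\kappa|$:
\begin{itemize}
\item[\rm(i)] $(X_2,\sigma)$ has bounded geometry, $|f_2^*\varphi|\leq\eta$ and $|\beta|\leq\eta\sigma$;
\item[\rm(ii)] $\sigma\leq Ch$ and $|d\kappa|\leq C(\eps)\delta/h$, and $(f_2,\kappa)$ is proper;
\item[\rm(iii)] if $m=\min_{\supp e}|f|>0$, then $|f_2|\geq c(m+h)$ on $Z\cap X_2$.
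\end{itemize}
\end{prop}

\begin{proof}
We write $o(1)$ for quantities which tend to zero with $\eps$, uniformly in all other data. We take $\delta$ so small that $X$ is $\eps$-close to flat at scale $\delta$. Apply Lemma \ref{graph}, and discard the edges with $m_I=0$ and any isolated vertices. If $m>0$, use Lemma \ref{planes} to choose the edges so that, for an edge at $p$ with direction $v$, the planes $Y_{\pm v}$ make an angle at least $c$ with $-f(p)$. Here and below the models are placed in a coassociative plane $O(\eps)$-close to $T_pX$.

\emph{Step 1: necks at the vertices.} Choose an axis $a_p$ at each vertex in turn, so that the following hold with absolute margins.
\begin{itemize}
\item[(a)] The arcs $\{ve^{\pm\theta a_p}:0\leq\sin\theta\leq\sqrt{5/12}\}$ in $S^3$, for distinct edge directions $v$ at $p$, are disjoint.
\item[(b)] The axes at adjacent vertices are distinct, when compared by parallel transport.
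\item[(c)] If $m>0$, the cone $C_{a_p}$ avoids the direction $-f(p)$.
\end{itemize}
For (a), a collision means $\bar v'v=e^{\theta'a_p}$ with $|\theta'|<\pi/2$. As $v$ and $v'$ are separated, this confines $\pm a_p$ to a small cap. So the three conditions exclude boundedly many sets of small measure.

Take disjoint balls of radius comparable to $\delta$ about the vertices, meeting $\Gamma$ in radial segments. Change $f$ by $O(\eps\delta)$ so that on each ball it is an isometry onto part of a coassociative plane, in normal coordinates. Add the form \eqref{trans} of this change to $T$. Inside each ball we now have $dT=-z$. Choose a concentric sphere on which the slice of $T$ has mass $O(\eps\delta^4)$, and replace $T$ inside it by the cone on the slice.

Put $\rho=\eps^{1/6}$. Replace each punctured ball by $f(p)+\rho\delta H_{a_p}$, with the planar end cut off at a radius comparable to $\delta$. Identify the two so that the angular variables in $S^3$ agree. Call the result $f_1:X_1\to\R^7$. It has bounded geometry for a scale $\sigma\geq c\rho\delta$, comparable to $|f_1-f(p)|$ on the necks and to $\delta$ elsewhere. As in Lemma \ref{neck}, the cut-off adds to the defect the derivative of a form of size $O(\rho^5\delta)$ supported in the cut-off region. Add this form to $T$. In each cell the mass of $T$ is now at most
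\begin{equation}\label{mass}
C(\eps\delta^3\sigma^2+\rho^5\sigma^5)=o(1)\sigma^5 .
\end{equation}
Each edge has become a proper curve in $X_1$, with both ends running out along conical ends.

\emph{Step 2: planes along the edges.} For an edge $I=[p,q]$ with direction $v$, choose an affine coassociative plane $Y_I$ through $f(p)$ and $f(q)$ which is $O(\eps)$-close to $Y_v$ or to $Y_{-v}$. The sign is fixed in Step 3. Give $Y_I$ a scale comparable to $\rho\delta+\dist(\cdot,\{f(p),f(q)\})$.

Consider the \emph{model curve} which follows the curves of Lemma \ref{planes} in the necks at $p$ and $q$, and follows the edge between them. By uniform transversality, $X_1$ meets $Y_I$ along a curve $\gamma_I$ within $o(1)\sigma$ of it. We ignore all other intersections. The two scales are comparable along $\gamma_I$. By (a) and Lemma \ref{graph}(ii), the curves $\gamma_I$ have disjoint tubular neighbourhoods of radius $c\sigma$ in $X_1$.

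In the coordinates $(t,y)$ of $Y_I$, the two halves of the model curve lie in the half-planes $y\in\R_+va_p\bar v$ and $y\in\R_+va_q\bar v$. In each half-plane the slope $u/\cos\theta$, measured from the vertex, is monotone along the curve. By (b), $\gamma_I$ therefore also has an embedded tubular neighbourhood of radius $c\sigma$ in $Y_I$.

Add to $T$ the strips joining the curves of Step 1 to the $\gamma_I$, with multiplicities $m_I$. Then $dT=f_1^*\varphi-\sum m_I\gamma_I$, and \eqref{mass} still holds. In $Y_I$, the curve $\gamma_I$ bounds a surface made of a region in each of the two half-planes and a thin strip. This has area $O(\sigma^2)$ in each cell, so with multiplicity $\pm m_I$ it also satisfies \eqref{mass}.

Apply Lemma \ref{smooth} on $X_1$ and on each $Y_I$. Outside tubes about the $\gamma_I$ of any small fixed relative radius, we obtain a potential $\beta_1=o(1)\sigma$. Let $\Sigma$ be a sphere linking $\gamma_I$ in $X_1$ outside such a tube, oriented as the boundary of a disc meeting $\gamma_I$ positively. Stokes' theorem gives
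\begin{equation}\label{period}
\int_\Sigma(\lambda-\beta_1)=m_I .
\end{equation}
Choosing the sign of the surface in $Y_I$, we can also achieve \eqref{period} for a linking sphere in $Y_I$ with either prescribed orientation.

\emph{Step 3: necks along the curves.} Parametrize $\gamma=\gamma_I$ by arclength $t$. Choose smoothly a coassociative plane $V_0(t)\ni\gamma'(t)$ which is $o(1)$-close to the tangent plane of $X_1$, and let $V_1$ be the direction of $Y_I$. These pairs lie in a fixed compact set of transverse pairs. Let $L_t\subset\Pi_0(t)\oplus\Pi_1(t)$ be the Lawlor neck whose flux has modulus $|m_I|$. The sign of its flux through $\Sigma$ does not depend on $t$. By \eqref{sign} we can choose $Y_I$ so that the flux is $m_I$. The size of $L_t$ is $\mu=|m_I|^{1/3}\leq C\rho^2\delta=o(1)\sigma$.

Cut off both ends of $L_t$ so that they are planar beyond radius $c\sigma/4$. Identify $\Pi_0(t)$ with the normal space of $\gamma$ in $X_1$ by projection. Replace the $c\sigma$-neighbourhoods of $\gamma$ in $X_1$ and $Y_I$ by the tube
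\[
\{f_1(\exp_{\gamma(t)}z_0)+z_1\ :\ z_0+z_1\in L_t,\ |z_0+z_1|<c\sigma\}.
\]
Doing this for every edge gives $f_2:X_2\to\R^7$. Since $\gamma_I$ is unknotted in $Y_I$, its complement is an open collar on the boundary of its tubular neighbourhood. So we may identify $X_2$ with $X_1\setminus\bigcup\gamma_I\subset X$.

On the tube let $r=|z_0+z_1|\geq c\mu$. The geometry is bounded for a new scale comparable to $r$ there. Comparison with $\R\times L_t$ bounds the defect by $o(1)+Cr/\sigma$. Comparison with $X_1\cup Y_I$ bounds it by $o(1)+C\mu^3/r^3$. Hence $e_2=f_2^*\varphi$ is $o(1)$.

\emph{Step 4: the potential.} The tube has coordinates in $\R\times S^2\times\R$ in which its metric is uniformly equivalent to $dt^2+(s^2+\mu^2)g_{S^2}+ds^2$. On the waist $\{s=0\}$ put
\[
\Phi(t)=\int_{\{t\}\times S^2}\lambda=m_I(1+o(1)).
\]
Let $\omega$ be the area form of $S^2$ with integral $1$. On the waist, $e_2=dt\w(\Phi'\omega+d\zeta_t)$ for 1-forms $\zeta_t$ on $S^2$ of norm $o(1)\mu$. Thus $(\Phi-m_I)\omega-dt\w\zeta_t$ is a potential there, of norm $o(1)\mu$. Extend it by integrating $e_2$ along the $s$-lines. This gives a potential $\beta_0=o(1)r$ on the tube, which satisfies \eqref{period} on every sphere homologous to the waist sphere.

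On each of the two shells $c\sigma/2<r<c\sigma$, the form $\beta_0-\beta_1$ is therefore closed, has zero period, and is $o(1)\sigma$. It has a primitive $\zeta=o(1)\sigma^2$. To see this, take such primitives on overlapping pieces of length comparable to $\sigma$. The overlaps are simply connected, so the primitives differ there by differentials of functions of size $o(1)\sigma^3$, which we cut off. With a radial cut-off $\chi$, the form $\beta_1+d(\chi\zeta)$ interpolates between $\beta_1$ and $\beta_0$. This proves (i).

\emph{Step 5: the map $\kappa$.} Let $\kappa$ collapse the inner part of each Harvey--Lawson neck, including its conical end, to its vertex. Arrange that $\kappa$ depends only on $t$ on each tube. Then $\kappa$ maps the tube to an arc of length $O(\delta)$, and is constant on its two tails. Extend $\kappa$ over $Y_I$ with values in this arc, making it homogeneous of degree zero outside a ball of radius $C\delta$. This is possible because the tails diverge at a definite angle. This gives (ii). Finally, (iii) follows from (c) and the choice of the edges.
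\end{proof}

\begin{thm}\label{correct}
There are absolute constants $\eps_0,c_0\in(0,1)$ and $C_0>1$ with the following property. Let $f:X\to\R^7$ be a compact 4-fold whose defect satisfies $|e|\leq\eps_0$ and is supported in an open set $O$ with closure in the interior of $X$. Let $R,\tau>0$ and $k$ be given.

Then there are a compact domain $X'$ with $X\setminus O\subset X'\subset X$, a coassociative immersion $f':X'\to\R^7$, and a smooth map $\kappa:X'\to X$ equal to the identity on $X\setminus O$, such that:
\begin{itemize}
\item[\rm(a)] $\|f'-f\|_{C^k(X\setminus O)}<\tau$;
\item[\rm(b)] $|f'|>R$ on $\partial X'\setminus\partial X$;
\item[\rm(c)] $|f'|\geq c_0\inf_O|f|$ on $X'\cap O$;
\item[\rm(d)] $|d\kappa|\leq C_0$ everywhere, and $|d\kappa|\leq\tau$ wherever $|f'-f\circ\kappa|\geq\tau$.
\end{itemize}
\end{thm}

\begin{proof}
We may assume that $R>2\sup|f|+1$. Enlarge $X$ slightly to an open 4-fold. Fix a compact neighbourhood $K$ of $X\setminus O$, and a neighbourhood $\Omega$ of $K$ with closure disjoint from $\supp e$.

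Apply Proposition \ref{surgery}, writing $\kappa_2$ for its map, and smooth the potential by Lemma \ref{smooth} with $z=0$. Then replace $\sigma$ by $\eta^{1/2}\sigma$. The first hypothesis of Proposition \ref{exact} now holds with constant $C\eta^{1/2}$. Fix $\eta$ small, which determines $\eps_0$. For small $\delta$ the hypotheses concerning $\Omega$ hold too, since $K$ and $\Omega$ do not depend on $\delta$. Apply that proposition with
\[
D=\{x\in X_2:\kappa_2(x)\in X\cup K,\ |f_2(x)|\leq4R\}.
\]

Choose a regular value $R'\in(R,2R)$ of $|f'|$. Let $X'$ be the union of those components of $\{|f'|\leq R'\}$, in the part lying over $X$, which meet $\partial X$. By Proposition \ref{exact}(i), these components cannot reach $\{|f_2|=3R\}$. So they are compact and coassociative. They contain $X\setminus O$, because removing the necks and tubes does not disconnect a component of $X$. This gives (b), and (a) holds for small $\delta$.

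Suppose that $m=\inf_O|f|>0$. On $X_2\cap O$ we have $|f_2|\geq c(m+h)$ for small $\delta$, while $\sigma\leq C\eta^{1/2}h$. So (c) follows from Proposition \ref{exact}(i) and (ii).

Let $\kappa$ be $\kappa_2$ precomposed with a map which collapses each punctured ball $\frac12U_p$ to $p$. Then $|d\kappa|\leq C\delta/h$, and $|f'-f\circ\kappa|\leq Ch$ wherever $d\kappa\neq0$. This gives (d) for small $\delta$.
\end{proof}

\section{Main Results}\label{results}

Since $\eps_0$ is absolute, Theorem \ref{correct} can be applied repeatedly with steps of a fixed size. We first use this to push the boundary far away.

\begin{prop}\label{push}
In the situation of Theorem \ref{main}, let $R>0$. There are a compact domain $X\subset N$, containing $K$ in its interior, and a coassociative immersion $g:X\to\R^7$ with $\|g-f\|_{C^k(K)}<\tau$ and $|g|>R$ on $\partial X$.
\end{prop}

\begin{proof}
Choose a compact domain $X_0\subset N$ containing $K$ in its interior, and a vector $b$ with $|f+b|>2R$ on $\partial X_0$. By the Smale--Hirsch covering homotopy theorem \cite{Hirsch}, there is a regular homotopy $f_t$, $t\in[0,1]$, of a neighbourhood of $X_0$ such that $f_0=f$, $f_t=f$ near $K$, and $f_t=f+tb$ near $\partial X_0$.

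Fix a small $r_0>0$. For $u\in X_0$ and $|x-f_t(u)|<2r_0$, let $\pi_t(x,u)$ be the point near $u$ whose image under $f_t$ is closest to $x$. Define vector fields on $\R^7$, depending on the parameter $u$, by
\[
V_t(x,u)=\chi(|x-f_t(u)|)\,(\partial_tf_t)(\pi_t(x,u)),
\]
where $\chi=1$ on $[0,r_0]$ and $\chi=0$ beyond $3r_0/2$. Let $\Psi_j^u$ be the flow from time $j/n$ to time $(j+1)/n$, and write $F_j=f_{j/n}$. For large $n$ the following hold.
\begin{itemize}
\item $|\partial_x\Psi_j^u-\id|+|\partial_u\Psi_j^u|=O(1/n)$.
\item $\Psi_j^u$ takes $F_j(u)$ to $F_{j+1}(u)$, and changes the distance from this point by a factor of at most $2$.
\item $\partial_u\Psi_j^u(x)=0$ if $|x-F_j(u)|<r_0/2$, since $V_t$ is locally independent of $u$ where $\chi=1$.
\item $\Psi_j^u(x)=x$ if $u$ is near $K$, or if $|x|>R_1$ for a fixed $R_1\geq R$.
\item $\Psi_j^u(x)=x+b/n$ if $u$ is near $\partial X_0$ and $|x-F_j(u)|<r_0/2$.
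\end{itemize}

We construct compact domains $X_j\subset X_0$, coassociative immersions $g_j:X_j\to\R^7$ and smooth maps $u_j:X_j\to X_0$, for $0\leq j\leq n$, such that:
\begin{itemize}
\item[(1)] $X_j$ contains a neighbourhood of $K\cup\partial X_0$ in $X_0$, on which $u_j=\id$ and $g_j$ is as $C^k$-close as we wish to $F_j$;
\item[(2)] $|g_j|>R_1$ on $\partial X_j\setminus\partial X_0$;
\item[(3)] $|du_j|\leq(2C_0)^{j-n}$ wherever $|g_j-F_j\circ u_j|\geq r_j=4^{j-n}r_0/2$.
\end{itemize}
Start with $g_0=f$ and $u_0=\id$. Given stage $j$, put $\tilde g=\Psi_j^{u_j}(g_j)$. By (3), $|du_j|\leq1$ wherever $\partial_u\Psi_j\neq0$. So $d\tilde g-dg_j=O(1/n)$, with a constant that depends only on the regular homotopy. Fix $n$ in advance so that $\tilde g$ has defect at most $\eps_0$ and changes lengths by a factor of at most $2$. By (1) and (2), the defect vanishes near $K\cup\partial X_j$.

Apply Theorem \ref{correct} to $\tilde g$, with radius $R_1$ and a very small tolerance $\tau'$. This gives $X_{j+1}$, $g_{j+1}$ and $\kappa$, and we put $u_{j+1}=u_j\circ\kappa$. Then (1) and (2) hold. For (3), suppose that $|g_{j+1}-F_{j+1}\circ u_{j+1}|\geq4r_j$ at a point $x$. There are two cases.
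\begin{itemize}
\item If $|g_{j+1}-\tilde g\circ\kappa|\geq\tau'$ at $x$, then $|du_{j+1}|\leq2\tau'\sup|du_j|$, which is as small as we wish.
\item Otherwise $|\tilde g-F_{j+1}\circ u_j|\geq2r_j$ at $\kappa(x)$. Then $|g_j-F_j\circ u_j|\geq r_j$ there, so $|du_{j+1}|\leq2C_0(2C_0)^{j-n}$ at $x$.
\end{itemize}
This completes the induction. Take $X=X_n$ and $g=g_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $R_0$ with $|f|+\tau<c_0R_0/4$ on $K$. Let $g_0:X_0\to\R^7$ be given by Proposition \ref{push}, with radius $R_0$ and tolerance $\tau/2$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ below $0.6$ and to $1$ above $0.7$. Fix an absolute $s>0$ so small that the maps
\[
G_R(x)=(1+s\chi(|x|/R))\,x
\]
take coassociative 4-folds to 4-folds with defect at most $\eps_0$. Put $R_j=(1+s)^jR_0$.

Suppose that $g_j:X_j\to\R^7$ is compact and coassociative, with $|g_j|>R_j$ on $\partial X_j$. Dilations preserve the coassociative condition, so the defect of $G_{R_j}\circ g_j$ is supported in
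\[
O_j=\{R_j/2<|g_j|<4R_j/5\}.
\]
Theorem \ref{correct} gives a coassociative immersion $g_{j+1}$ of a compact domain $X_{j+1}\subset X_j$, with $|g_{j+1}|>R_{j+1}$ on $\partial X_{j+1}$. It is as close as we wish to $G_{R_j}\circ g_j$ in $C^{k+j+1}(X_j\setminus O_j)$, and $|g_{j+1}|\geq c_0R_j/2$ on $X_{j+1}\cap O_j$.

Let $M_j=\{x\in X_j:|g_j(x)|<c_0R_j/3\}$. This is an open subset of $N$ with compact closure, and $G_{R_j}\circ g_j=g_j$ on it. If the tolerances are small enough, then
\[
K\subset M_0,\qquad\overline{M_j}\subset M_{j+1},\qquad|g_{j+1}|\geq c_0R_j/4\ \text{ on }M_{j+1}\setminus M_j .
\]
If they also decrease quickly enough, the $g_j$ converge smoothly on compact subsets of $M=\bigcup M_j$ to a coassociative immersion $f'$. It satisfies $\|f'-f\|_{C^k(K)}<\tau$, and $|f'|\geq c_0R_j/5$ outside $M_j$. So $f'$ is proper.
\end{proof}

\section{Examples}\label{exs}

\subsection{The Cauchy problem}

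A compact real analytic 3-fold in $\R^7$ on which $\varphi$ vanishes lies in a local coassociative 4-fold \cite[\S IV.4]{HL}. By Theorem \ref{main}, it is therefore a smooth limit of 3-folds which lie in \emph{proper} coassociative 4-folds. Thus the Cauchy problem has a global solution for a dense set of such data. In the same way, every compact piece of a 2-ruled coassociative 4-fold, such as one given by the evolution equations of \cite{Lotay1}, is approximated by complete examples.

\subsection{Prescribed topology}

\begin{thm}\label{top}
Let $W$ be a compact oriented 4-manifold built from handles of index at most $2$. Then there is a proper coassociative 4-fold $M$ in $\R^7$ which contains $W$ as a smoothly embedded domain and retracts onto it.
\end{thm}

\begin{proof}
Let $W^+$ be $W$ with an open collar attached. The bundle $\Lambda^2_+\oplus TW^+$ has a $\mathrm G_2$-structure for which $TW^+$ is coassociative. This structure is trivial, since $\mathrm G_2$ is simply connected and $W$ has a 2-dimensional spine. So there is a bundle monomorphism $TW^+\to\R^7$ with coassociative image planes. Gromov's h-principle for open, diffeomorphism invariant relations on open manifolds \cite{EM} gives an immersion of $W^+$ with $|e|\leq\eps$, for any $\eps>0$.

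Apply Lemmas \ref{graph} and \ref{smooth} with $\sigma=\delta$. We obtain a potential of size $O(\eps\delta)$ near $W$, outside a thin neighbourhood of a graph $\Gamma$. Now apply Proposition \ref{exact} there, with $K$ empty and scale $\eps^{1/2}\delta$. This gives a coassociative immersion of $W$ minus a regular neighbourhood of $\Gamma$ and a finite set.

By general position, the spine of $W$ can be isotoped into this region. A regular neighbourhood of the spine is diffeomorphic to $W$, so $W^+$ admits a coassociative immersion. Theorem \ref{main}, with $N=W^+$ and $K=W$, gives $W\subset M\subset W^+$.
\end{proof}

In particular, every integral symmetric bilinear form occurs as the intersection form on a direct summand of $H_2(M)$, for some proper coassociative $M$. For instance, $M$ may contain an embedded sphere of self-intersection $+1$. This cannot happen for a product of $\R$ with a 3-manifold. Nor can it happen for a proper complex surface in $\C^3$, which is Stein and so obeys the adjunction inequality \cite{LM}. We have not treated 4-manifolds which require 3-handles.

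\appendix
\section{Appendix}

\subsection{Calculations for the models}\label{calc}

For vectors $A_i=(y_i,x_i)$ we have
\[
\varphi(A_1,A_2,A_3)=\det(y_1,y_2,y_3)-\langle y_1x_2,x_3\rangle-\langle y_2x_3,x_1\rangle-\langle y_3x_1,x_2\rangle .
\]
Put $s=ur$. At $p=1$ the tangent space of $H_i$ is spanned by $(s'i,r')$, $(0,ri)$, $(-2sk,rj)$ and $(2sj,rk)$. The only component of $\varphi$ on these vectors which is not identically zero is $s'(4s^2-r^2)-4srr'$. This vanishes because $s(5r^2-4s^2)^2$ is constant. So our normalization of $H_a$ is coassociative.

\begin{proof}[Proof of Lemma \ref{planes}]
By equivariance we may take $v=1$. Put $c=\pm1/\sqrt3$. Then $Y_{\pm1}$ is spanned by $(0,1)$, $(i,ci)$, $(j,cj)$ and $(k,ck)$. The form $\varphi$ is $1-3c^2=0$ on the last three vectors, and it vanishes on every triple containing the first.

The plane is the zero set of $\Im x-cy$. On $H_a$ this function equals
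\[
r\,p\,(\Im p-cua)\,\bar p .
\]
So the intersection is given by $\Im p=cua$, and we take the component with $\mathrm{Re}\,p>0$. On it $\mathrm{Re}\,p\geq\sqrt{7/12}$, so the derivative of $\Im p$ along $S^3$ is uniformly invertible. This proves transversality.

A nonzero vector lies in $C_a$ for at most one $a$, and in $Y_v$ for at most two $v$. The last assertion follows by compactness.
\end{proof}

\subsection{The linear problem on the Harvey--Lawson neck}

Use the scale $r$ on $H_a$. Let $\varpi$ be a positive weight equal to $r^{-7/2}$ on the planar end and to $r^\nu$ on the conical end.

\begin{lem}\label{linear}
For some $\nu\in(-2,-1)$ there is a linear map $S\mapsto\alpha$, from 2-forms to self-dual 2-forms on $H_a$, with
\[
d\alpha=dS,\qquad\sup_x\,r[\alpha]_x/\varpi\leq C\sup_x\,r|S|_x/\varpi .
\]
On bounded sets it is continuous for locally uniform convergence.
\end{lem}

\begin{proof}
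The operator $d^*\oplus d^-$, from 1-forms of rate $\nu+1$ to forms of rate $\nu$ on both ends, is Fredholm for $\nu$ outside a discrete set. Its cokernel consists of the pairs $(h,\omega)$ of rate $-4-\nu<-2$ with $dh+d^*\omega=0$. See \cite{LMc}, and \cite{Mar} for the H\"older version.

For such a pair, $h$ is harmonic and decays, so $h=0$. Then $\omega$ is closed and anti-self-dual. In the cylindrical metric on $S^3\times\R$ it decays exponentially at both ends. Integrating along $\R$ gives a bounded primitive, and Stokes' theorem gives $\int|\omega|^2=-\int\omega\w\omega=0$. So the operator is onto. Solve $d^-\xi=S^-$ and put $\alpha=S-d\xi$. This form is self-dual of rate $\nu$, and $d\alpha=dS$.

We now improve the decay on the planar end, where the metric is Euclidean up to $O(r^{-10})$. Let $\alpha^\pm$ be the Euclidean parts of $\alpha$. Then $\alpha^-=O(r^{\nu-10})$, and $d\alpha^+=d(S-\alpha^-)$. On $\R^4$ the Laplacian is an isomorphism from rate $-3/2$ to rate $-7/2$. So \eqref{solve}, applied to a cut-off of $S-\alpha^-$, gives a Euclidean self-dual form $\alpha_1$ of rate $-7/2$ with $d\alpha_1=d\alpha^+$ near infinity.

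The form $\alpha^+-\alpha_1$ is closed, self-dual and decaying, so its components have an expansion in homogeneous harmonic functions. Each term is closed. A term of degree $-2$ is $\omega_0/r^2$ with $\omega_0$ constant, and this is closed only if $\omega_0=0$. A term of degree $-3$ would invert to a closed anti-self-dual form of degree $-1$, and there are no harmonic functions of that degree on $\R^4\setminus0$. Hence $\alpha^+-\alpha_1=O(r^{-4})$, and $\alpha$ has the required decay.

The closed self-dual forms of weight $\varpi$ make up a finite-dimensional space. We make $\alpha$ unique by finitely many orthogonality conditions against compactly supported forms. The bound then follows from the closed graph theorem. Continuity follows from uniqueness and the Arzel\`a--Ascoli theorem.
\end{proof}

\end{document}
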